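\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\calO}{\mathcal O}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[On the pluricanonical embeddings of ball quotients]{On the pluricanonical embeddings of ball quotients and Fujita's theorem for nef divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every compact ball quotient $X$ the system $|mK_X|$ is free for $m\ge 7$ and very ample for $m\ge 16$, whatever the dimension and the lattice. The same bounds hold for quotients of products of discs and Lie balls by lattices in the connected automorphism group, and for cusp forms on neat arithmetic quotients of all these domains.

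The main tool is a freeness theorem in which numerical dimensions replace the dimension. If $P_1,\dots,P_r$ are nef line bundles with ample sum on a projective manifold, then $K_X+\sum m_iP_i$ is free as soon as $m_i\ge e\,\nu(P_i)$ for all $i$.
\end{abstract}

\maketitle

Let $X$ be a complex projective manifold of dimension $n$ with ample canonical class, and let $\varphi_{mK}$ be the map defined by $|mK_X|$. For surfaces $\varphi_{mK}$ is an embedding when $m\ge5$, by Bombieri \cite{Bom}, and much is known about the exceptions for smaller $m$. In particular Borrelli \cite{Bor} shows that a minimal surface without genus $2$ pencils, whose bicanonical map factors through a double cover of a rational or ruled surface, is a Du Val double plane.

No bound like Bombieri's holds in all dimensions at once: for $n$ even $\varphi_{(n+2)K}$ need not be birational \cite{Cat}. On the other hand, Lefschetz's theorem embeds every abelian variety by the third power of any polarization. It is natural to ask whether uniformization gives a similar bound in general type. For surfaces the uniformized case consists of the ball quotients and the bidisc quotients, and the latter include Du Val double planes with $K^2=8$ (cfr. \cite{Par}, \cite{Pol}).

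The available results on very ampleness depend on the dimension or on the injectivity radius. Hwang and To \cite{HT} bound the Seshadri constants of $K_X$ on a ball quotient in terms of the injectivity radius, and Yeung \cite{Ye} embeds sufficiently deep covers; see also \cite{Wu}. For ball quotients with cusps, G.~Di Cerbo and L.~Di Cerbo \cite{DD} embed the open part when $m\ge 2(n+1)^3$.

Fujita's freeness conjecture, recently proved in \cite{OAI} after \cite{AS}, \cite{GL}, \cite{Han}, shows that $|mK_X|$ is free for $m\ge n+2$. It gives the freeness of $|2K_X|$ for those compact ball quotients whose group lifts to $SU(n,1)$, but it says nothing about separation of points or tangent vectors.

To state our result, let $\Omega=\Omega_1\times\dots\times\Omega_r$ be a bounded symmetric domain with irreducible factors $\Omega_i$. We call a lattice $\Gamma$ in the identity component $\Aut(\Omega)^0$ \emph{admissible} if it is either torsion free and cocompact, or arithmetic and neat. Set $X=\Gamma\backslash\Omega$. Let $\bar X$ be a smooth projective toroidal compactification with simple normal crossing boundary $B$, so that $\bar X=X$ and $B=0$ in the compact case. The space of cusp forms of weight $m$ is
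\[
S_m(X)=H^0(\bar X,mK_{\bar X}+(m-1)B).
\]
By a Lie ball we mean a domain of type IV, associated with $SO(2,k)$, $k\ge 3$. Throughout, $e=2.718\dots$

\begin{theorem}\label{main}
Let $\Gamma$ be an admissible lattice, and choose $m_0$ according to any of the following cases that applies:
\begin{itemize}
\item[$i)$] $m_0=7$, if $\Omega$ is a ball;
\item[$ii)$] $m_0=7$, if $\Omega$ is a product of discs and Lie balls;
\item[$iii)$] $m_0=4$, if $\Omega$ is a polydisc;
\item[$iv)$] $m_0=\lceil e\max_i\dim\Omega_i\rceil+1$, for any $\Omega$.
\end{itemize}
Then:
\begin{itemize}
\item[$a)$] for $m\ge m_0$ the forms in $S_m(X)$ have no common zero on $X$;
\item[$b)$] for $m\ge 2m_0+2$ they separate points and tangent vectors of $X$.
\end{itemize}
In particular, $mK_X$ is very ample for $m\ge16$ on every compact ball quotient.
\end{theorem}

For a polydisc the canonical class is a sum of $n$ nef classes of numerical dimension one. We exploit this by the following general theorem, where $\nu(P)$ denotes the numerical dimension of a nef divisor $P$.

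\begin{theorem}\label{mixed}
Let $P_1,\dots,P_r$ be nef line bundles on a complex projective manifold $X$, with $\sum P_i$ ample. If the integers $m_i$ satisfy $m_i\ge e\,\nu(P_i)$ for all $i$, then $K_X+\sum m_iP_i$ is base point free.
\end{theorem}

Fujita's freeness statement gives this conclusion when all $m_i\ge n+1$. Products of projective spaces show that $m_i\ge\nu(P_i)+1$ is needed, so the theorem is optimal up to the factor $e$.

We minimize an exponential sum over valuations through a given point. The functional is a finite version of the $H$-invariant of K-stability \cite{HL}. We improve the minimizer at a general point of its centre and then specialize back, as in \cite{AS}. As we understand it, this scheme, with a sumset estimate for the first variation, is that of \cite{OAI}, and we claim no credit for it; we prove all of it that we need. What we add is Lemma \ref{peel}, which replaces $n$ by numerical dimensions, and the use of a divisibility property of degrees in ball quotients. To pass from $(a)$ to $(b)$ we take traces of products of sections on a cover. This follows Koll\'ar's use of products of $L^2$ sections \cite{Ko}, combined with a stabilizer argument of Kneser type.

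Section 1 collects the standard facts we use. In \S2 we construct the minimizing valuation, and in \S3 we bound its centre and prove Theorem \ref{mixed}. Theorem \ref{main} is proved in \S4, and \S5 contains some consequences.

\section{Notation and set up}

We work over $\C$. Subvarieties are closed and irreducible, $\equiv$ is numerical equivalence, and $\mathcal J$ denotes a multiplier ideal. In \S1.1, \S2 and \S3, $X$ is any projective manifold of dimension $n\ge1$ and $x$ is a point of $X$.

\subsection{Valuations and log canonical centres.}
All valuations are quasi-monomial, the trivial one included. We write $a(v)$ for the log discrepancy of $v$ over $X$, and $\Val_y$ for the set of valuations whose centre contains the point $y$. We use the following facts.

\begin{itemize}
\item[(V1)] If $v\in\Val_x$, then $v(s)\le a(v)\mult_x(s)$ for every nonzero section $s$ of a line bundle \cite[9.5.13]{La}.
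\item[(V2)] Let $Y\to X$ be a log resolution of $\sum\dv(s_i)$. The retraction of $v$ to a monomial valuation on $Y$ preserves every $v(s_i)$, does not increase $a(v)$, and can only enlarge the centre \cite[\S\S4--5]{JM}.
\item[(V3)] In an algebraic family of pointed smooth varieties with ideals $\mathfrak a$, the locus where $\mathfrak a^c$ is not log canonical (lc) at the marked point is closed \cite[\S9.5.D]{La}.
\item[(V4)] On a smooth variety, for $c>0$,
\[
\mathcal J\big((\mathfrak a_1+\dots+\mathfrak a_N)^c\big)=\sum_{c_1+\dots+c_N=c}\mathcal J(\mathfrak a_1^{c_1}\cdots\mathfrak a_N^{c_N}),
\]
where all $c_i\ge0$ (\cite{Ta}, \cite{JoM}).
\item[(V5)] Let $A$ be an ample $\Q$-divisor, and let $D\equiv\lambda A$ be effective and lc at $x$. Suppose that its minimal lc centre $Z$ through $x$ has dimension $k>0$, and that $A^k\cdot Z>\tau^k$ with $\tau>0$. Then there is an effective $\Q$-divisor $D'\equiv\lambda'A$, with $\lambda'\le\lambda+k/\tau$, which is lc at $x$ and has an lc centre through $x$ of dimension less than $k$ (\cite{AS}, \cite[\S10.4]{La}).
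\end{itemize}

A $\Q$-divisor $P$ is \emph{ample at $x$} if $P\sim_\Q A+F$ with $A$ ample, $F$ effective and $x\notin\operatorname{Supp}F$. If $P$ is also nef, then $P^{\dim Z}\cdot Z>0$ for every subvariety $Z\ni x$.

A $\Q$-divisor $G$ \emph{isolates $x$} if there is an effective $\Q$-divisor $D$ such that $G-D$ is ample and $x$ is an isolated point of the non-klt locus of $(X,D)$. This property is preserved by adding a nef divisor to $G$. If $G$ is integral and isolates $x$, then Nadel vanishing \cite[9.4.8]{La} gives a section of $K_X+G$ which does not vanish at $x$.

\begin{lemma}\label{tie}
Let $G$, $P$ be $\Q$-divisors with $P$ ample at $x$. Assume that for every ample $\Q$-divisor $A$ there is an effective $\Q$-divisor $D$, lc at $x$ and with $\{x\}$ as an lc centre, such that $G+A-D$ is nef. Then $G+\eta P$ isolates $x$ for every rational $\eta>0$.
\end{lemma}

\begin{proof}
Write $\eta P\sim_\Q 2A+F$ with $A$ ample and $x\notin\operatorname{Supp}F$, and take $D$ for this $A$. Let $E$ be an lc place with centre $x$. For $\ell\gg j\gg0$ let $C$ be a general member of $|\calO_X(\ell A)\otimes\mathfrak m_x^j|$, so that $\operatorname{ord}_EC\ge\operatorname{ord}_ED$.

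For small rational $\delta>0$, the divisor $D'=(1-\delta)D+\delta C+F$ is not klt at $x$. It is klt in a punctured neighbourhood of $x$, by Bertini's theorem. Finally
\[
G+\eta P-D'\sim_\Q(G+A-D)+A+\delta(D-C)
\]
is ample.
\end{proof}

\subsection{Locally symmetric varieties.}\label{lsv}
Let $\Gamma$ be admissible and set $L=K_{\bar X}+B$. By Mumford \cite[\S1, \S3]{Mu} the following hold; in the compact case they are classical.
\begin{itemize}
\item[(M1)] A homogeneous Hermitian bundle on $\Omega$ descends to $X$ and has a canonical extension to $\bar X$, on which the metric has logarithmic growth. Polynomials in the Chern forms represent, as currents, the same polynomials in the Chern classes of the extensions.
\item[(M2)] The extension of $\Omega^1_X$ is $\Omega^1_{\bar X}(\log B)$. The divisor $L$ is the pull-back of an ample class on the Baily--Borel compactification. Hence it is nef, and ample at every point of $X$.
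\end{itemize}

The extension of a homogeneous line bundle with semipositive curvature is nef. Indeed, by logarithmic growth its local weights extend across $B$ as plurisubharmonic functions with zero Lelong numbers, and Demailly's regularization theorem \cite{De} applies.

\section{Proof of Theorem \ref{mixed}: part I}

In this section and the next we prove the following criterion. It also covers the case of the ball.

\begin{theorem}\label{crit}
Let $M_1,\dots,M_r$ be nef $\Q$-divisors, let $A$ be an ample $\Q$-divisor, and set $L=A+\sum M_i$. Let $\nu_i$ be positive integers with $\nu(M_i)\le\nu_i\le n$. For $w\in\Q^r_{\ge0}$ put
\[
M_w=\sum w_iM_i,\qquad \nu_w=\sum w_i\nu_i .
\]
Let $0\le k_0<n$, and let $\mathcal W\subset\Q^r_{\ge0}\setminus\{0\}$ be a finite set. Assume that for every subvariety $Z\ni x$ of dimension $k>k_0$ there is $w\in\mathcal W$ with
\begin{equation}\label{hyp}
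(M_w^k\cdot Z)^{1/k}>\Big(1+\frac1k\Big)\nu_w .
\end{equation}
Then there is an effective $\Q$-divisor $D\sim_\Q L$ which is lc at $x$ and has an lc centre through $x$ of dimension at most $k_0$.
\end{theorem}

Let $m$ be large and divisible, and let $N=h^0(X,mL)$. For a basis $s=(s_1,\dots,s_N)$ of $H^0(X,mL)$, a valuation $v$ and a point $y\in X$, define
\[
F(v,s)=a(v)+\log\sum_{i=1}^N e^{-v(s_i)/m},\qquad
\Psi(y)=\inf_{s}\ \inf_{v\in\Val_y}F(v,s).
\]

\begin{lemma}\label{exist}
The infimum $\Psi(x)$ is attained. There is $\kappa>0$, independent of $m$, such that every minimizer $(v,s)$ satisfies $\sum e^{-v(s_i)/m}\ge\kappa m^n$.
\end{lemma}

\begin{proof}
Choose $0<\epsilon\le\frac12$ such that $mL$ separates $\lfloor\epsilon m\rfloor$-jets at $x$ for all large divisible $m$. In any basis at least $(\epsilon m)^n/n!$ elements have multiplicity at most $\epsilon m$ at $x$. So (V1) gives
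\begin{equation}\label{izumi}
\sum e^{-v(s_i)/m}\ge \frac{(\epsilon m)^n}{n!}\,e^{-a(v)/2}\qquad(v\in\Val_x).
\end{equation}
The trivial valuation has $F=\log N$, and $N=O(m^n)$. Hence $F(v,s)\le\log N$ forces $a(v)$ to be bounded independently of $m$ and $s$. The second assertion now follows from \eqref{izumi}.

For fixed $s$ we may, by (V2), restrict to monomial valuations on a log resolution of $\sum\dv(s_i)$. Those in $\Val_x$ form a finite union of closed simplicial cones. On each cone $a(v)$ and the $v(s_i)$ are linear, and the sublevel sets of $a$ are compact. So the infimum over $v$ is attained.

Now stratify the variety of bases so that log resolutions exist in families. Then only finitely many cones and linear functions occur as $s$ varies. Hence the minimum over $v$ takes only finitely many values.
\end{proof}

\begin{proposition}\label{semi}
$a)$ For every real $\beta$, the set $\{y\in X:\Psi(y)<\beta\}$ is a countable union of Zariski closed sets.

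$b)$ Let $(v,s)$ compute $\Psi(x)$, with $v$ nontrivial. Then there is an effective $\Q$-divisor $D\sim_\Q L$, lc at $x$, having the centre of $v$ as an lc centre.
\end{proposition}

\begin{proof}
For $\lambda\in\mathbb R^N$ put
\[
\mu_y(s,\lambda)=\inf_{u\in\Val_y}\Big(a(u)+\max_i\big(\lambda_i-u(s_i)/m\big)\Big).
\]
Directly from the definitions,
\begin{equation}\label{mu}
\Psi(y)\le\mu_y(s,\lambda)+\log\sum e^{-\lambda_i}.
\end{equation}
Taking $\lambda_i=u(s_i)/m$ shows that $\Psi(y)$ is the infimum of the right hand side over all $s$ and $\lambda$. By continuity, rational $\lambda$ suffice.

Let $\lambda$, $\alpha$ and $b$ be rational, with $b>\alpha$ and $b>\lambda_i$ for all $i$. Choose an integer $q>0$ such that the numbers $b_i=mq(b-\lambda_i)/(b-\alpha)$ are integers. On $X\times\mathbb A^1$, with coordinate $t$ on $\mathbb A^1$, consider the ideal
\[
\mathfrak a=(s_1^qt^{b_1},\dots,s_N^qt^{b_N}).
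\]
We claim that
\begin{equation}\label{lc}
\mu_y(s,\lambda)\ge\alpha\iff \mathfrak a^{1/mq}\text{ is lc at }(y,0).
\end{equation}
If $Y$ is a log resolution of $\sum\dv(s_i)$, then $\mathfrak a$ is locally monomial on $Y\times\mathbb A^1$. Log canonicity can therefore be tested on the monomial extensions of valuations $u\in\Val_y$ which give $t$ a weight $\tau\ge0$. The condition is
\[
a(u)+\tau\ge\min_i\Big(\frac{u(s_i)}m+\tau\,\frac{b-\lambda_i}{b-\alpha}\Big).
\]
By homogeneity and continuity we may take $\tau=b-\alpha$, and this gives \eqref{lc}.

$a)$ Order the weights so that $\lambda_1\ge\dots\ge\lambda_N$. Then $\mu_y(s,\lambda)$ depends on $s$ only through the flag of subspaces $\langle s_1,\dots,s_i\rangle$. Bases can be chosen algebraically, locally on the flag variety. So, by \eqref{lc} and (V3), the condition $\mu_y(s,\lambda)<\alpha$ is closed in the product of $X$ with the flag variety. The flag variety is complete, so the projection of this locus to $X$ is closed. The set $\{\Psi<\beta\}$ is the union of these projections over all rational $\lambda,\alpha$ with $\alpha+\log\sum e^{-\lambda_i}<\beta$.

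$b)$ Put $\lambda_i=v(s_i)/m$. By \eqref{mu} we have $\mu_x(s,\lambda)\ge a(v)$. Fix a large rational $b$, and take rational numbers $\lambda_i'\ge\lambda_i$ and $\alpha\le a(v)$ close to $\lambda_i$ and $a(v)$. Then $\mu_x(s,\lambda')\ge\alpha$. By \eqref{lc}, the corresponding ideal $\mathcal J(\mathfrak a^{c/mq})$ is trivial at $(x,0)$ for every $c<1$.

One of the summands in (V4) must then be trivial at $(x,0)$. So there are $p_i\ge0$ with $\sum p_i=1$ such that
\[
\frac cm\sum p_i\dv(s_i)+c\Big(\sum p_i\frac{b-\lambda'_i}{b-\alpha}\Big)\{t=0\}
\]
is klt at $(x,0)$. Let $c\to1$, $\lambda'\to\lambda$ and $\alpha\to a(v)$, and let $p$ be a limit point of the corresponding vectors. Then $D=\frac1m\sum p_i\dv(s_i)$ is lc at $x$, and $\sum p_i(b-\lambda_i)\le b-a(v)$. The last inequality says that $v(D)\ge a(v)$.

Realize $v$ as a monomial valuation on a log resolution of $\sum\dv(s_i)$. Every divisor on which $v$ has positive weight then has log discrepancy $0$ for $(X,D)$. These equalities, and log canonicity at $x$, are rational linear conditions on $p$. So we may take $p$ rational, and the claim follows.
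\end{proof}

\section{Proof of Theorem \ref{mixed}: part II}

It remains to bound the centre of the minimizer. Fix $m$ and a valuation $v$. For a line bundle $G$ put
\[
\Phi(G)=\int_0^\infty e^{-u}\,\dim\frac{H^0(X,G)}{\{s:v(s)>mu\}}\,du .
\]
For any basis $(s_i)$ of $H^0(X,G)$ we have $\sum e^{-v(s_i)/m}\ge\Phi(G)$, with equality when the basis is adapted to the filtration by $v$.

The following lemma is where numerical dimensions enter. Its error term does not depend on $v$.

\begin{lemma}\label{peel}
Let $H$ be very ample, let $1\le\nu\le n$, and let $G$ be a line bundle with $G-\nu H-K_X$ ample. Let $T$ be the intersection of $\nu+1$ general members of $|H|$, which is empty if $\nu=n$. Then for integers $0\le c'\le c$ with $c>0$,
\[
\Phi(G+c'H)\ge\Big(\frac{c'}c\Big)^\nu\Phi(G+cH)-\binom{c+\nu}{\nu+1}h^0(T,G+cH).
\]
\end{lemma}

\begin{proof}
Let $y_0,\dots,y_\nu$ be the equations of $T$ and let $S=\C[y_0,\dots,y_\nu]$. Consider the $S$-module $R=\bigoplus_{j\ge0}H^0(X,G+jH)$ and its submodule $R'=SR_0$.

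By the Koszul complex and Kodaira vanishing, for $j\ge1$ the kernel of the restriction $R_j\to H^0(T,G+jH)$ is $\sum y_iR_{j-1}$. So in each degree $1\le j\le c$ the module $R$ needs at most $h=h^0(T,G+cH)$ new generators. Therefore
\begin{equation}\label{err}
\dim(R/R')_c\le h\sum_{j=1}^c\binom{c-j+\nu}{\nu}=h\binom{c+\nu}{\nu+1}.
\end{equation}

Next, if $Q$ is a finitely generated graded $S$-module generated in degree $0$, then $\dim Q_j/\binom{j+\nu}\nu$ is non-increasing in $j$. To see this, pass to an initial submodule, which reduces us to $Q=S/I$ with $I$ a monomial ideal. For each monomial $y^\alpha\in I_j$, count $y_iy^\alpha$ with weight $\alpha_i+1$. The total weight is $(j+\nu+1)\dim I_j$, and each monomial of degree $j+1$ receives weight at most $j+1$. Hence $(j+\nu+1)\dim I_j\le(j+1)\dim I_{j+1}$, as required.

For $u\ge0$ the sections with $v>mu$ form a submodule of $R$. Let $Q$ be the image of $R'$ in the quotient. The previous paragraph gives $\dim Q_{c'}\ge(c'/c)^\nu\dim Q_c$. Combine this with \eqref{err} and integrate against $e^{-u}du$.
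\end{proof}

For $\zeta\in\N^k$ we write $|\zeta|=\sum\zeta_i$.

\begin{lemma}\label{elem}
$a)$ If $U,V\subset\N^k$ are finite and non empty, then
\[
\#(U+V+\{0,1\}^k)^{1/k}\ge(\#U)^{1/k}+(\#V)^{1/k}.
\]

$b)$ The average of $|\zeta|$ over $U$ is at least $\frac k{k+1}(k!\,\#U)^{1/k}-\frac k2$.

$c)$ Let $Z$ be a $k$-dimensional subvariety of a projective space, of degree at least $d$. For $\ell\ge d$, the forms of degree $\ell$ restrict on $Z$ to a space of dimension at least $d(\ell-d)^k/k!$.
\end{lemma}

\begin{proof}
For $(a)$, apply the Brunn--Minkowski inequality to $U+[0,1]^k$ and $V+[0,1]^k$. For $(b)$, compare $U+[0,1]^k$ with the simplex $\{\zeta\ge0,\ |\zeta|\le(k!\,\#U)^{1/k}\}$, which has the same volume.

For $(c)$, we may assume that $Z$ is not linear. A general projection maps it onto a hypersurface of the same degree in $\mathbb P^{k+1}$, with equation monic in the last variable. The monomials of degree $\ell$ whose last exponent is less than $d$ are independent on this hypersurface.
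\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
\emph{Step 1: choice of constants.} The numbers $M_w^k\cdot Z$ have bounded denominators. So there is $\theta>1$ such that \eqref{hyp} remains true with its right hand side multiplied by $\theta$.

Fix a rational $t>0$ so small that, for all $w\in\mathcal W$, we have $tw_i<1$ and
\begin{equation}\label{t}
1-t\nu_w>\frac1{1+\theta t\nu_w}.
\end{equation}
Let $0<\delta<1/r$ be rational, and set $M_i'=M_i+\delta A$ and $M'_w=\sum w_iM'_i$. These divisors are ample, and so is $L-\sum M_i'$. Since $\nu(M_i)\le\nu_i$, there is a constant $C$, independent of $\delta$, such that
\[
\sum_{i:\ \nu_i<n}(M'_i)^{\nu_i+1}\cdot L^{n-\nu_i-1}<C\delta .
\]
Fix $\delta$ so small that \eqref{t} still holds after subtracting $C\delta/\kappa$ from its left hand side. Then fix $q$ such that all $qM'_i$ and $qM'_w$ are very ample line bundles.

Finally, let $m$ be large and divisible. All error terms below depend only on the data fixed so far.

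\emph{Step 2: leading exponents.} Let $v$ be the valuation of a minimizer, as in Lemma \ref{exist}. Let $Z$ be its centre and $k=\dim Z$. By Proposition \ref{semi}$(b)$ it is enough to prove that $k\le k_0$. Suppose that $k>k_0$, and choose $w$ as in \eqref{hyp}.

Realize $v$ as a monomial valuation along a stratum $W$ of a log smooth model $Y\to X$; if $v$ is trivial, take $W=Y=X$. Let $\eta\in W$ be a general point and $y\in Z$ its image. Then $Z$ is smooth at $y$, and $W\to Z$ is smooth at $\eta$. Choose coordinates $(u,z,u')$ on $Y$ centred at $\eta$, such that:
\begin{itemize}
\item[-] the $u_j$ define $W$, and $v$ is monomial in them with positive weights;
\item[-] $z_1,\dots,z_k$ are pulled back from $X$ and restrict to coordinates on $Z$ at $y$.
\end{itemize}

Order the monomials first by $v$-weight, then by total degree in $z$, then lexicographically. For a line bundle $G$, trivialized near $y$, let $\Lambda(G)\subset\N^n$ be the set of least exponents of its nonzero sections. Then
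\[
\Lambda(G)+\Lambda(G')\subset\Lambda(G+G').
\]
A basis with distinct least exponents is adapted to $v$. Choose such a basis $s$ of $H^0(X,mL)$. Then $(v,s)$ is again a minimizer, so $\Phi(mL)\ge\kappa m^n$.

Let $\zeta_i\in\N^k$ be the $z$-part of the least exponent of $s_i$. We will prove that
\begin{equation}\label{mean}
\frac1{\Phi(mL)}\sum_i e^{-v(s_i)/m}\,\frac{|\zeta_i|}m>k .
\end{equation}

\emph{Step 3: a lower bound.} Put $G=mL-mtM'_w$. We pass from $mL$ to $G$ by removing the divisors $mtw_iM'_i$ one at a time. At the $i$-th stage apply Lemma \ref{peel} with
\[
H=qM_i',\qquad \nu=\nu_i,\qquad c=m/q,\qquad c'=(1-tw_i)m/q .
\]
The ampleness hypothesis holds for large $m$, because $L-\sum M_i'$ is ample. The error term is zero if $\nu_i=n$. Otherwise it is at most
\[
\binom{c+\nu_i}{\nu_i+1}h^0(T,mL)\le\Big((M'_i)^{\nu_i+1}\cdot L^{n-\nu_i-1}+o(1)\Big)m^n .
\]
Since $\prod(1-tw_i)^{\nu_i}\ge1-t\nu_w$, we obtain
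\begin{equation}\label{lower}
\frac{\Phi(G)}{\Phi(mL)}\ge1-t\nu_w-\frac{C\delta}\kappa .
\end{equation}

\emph{Step 4: an upper bound.} If a section does not vanish identically on $Z$, its terms of $v$-weight zero form the expansion of its restriction to $Z$. So its least exponent involves $z$ only.

Put $H=qM'_w$ and $\ell=mt/q$. Let $V\subset\N^k$ be the set of least exponents of the sections of $(\ell-k)H$ which do not vanish identically on $Z$. As $H$ is very ample, $\Lambda(kH)$ contains the cube $\{0,1\}^k$ in the $z$-variables. Therefore
\begin{equation}\label{sum}
\Lambda(G)+V+\{0,1\}^k\subset\Lambda(mL).
\end{equation}
Set $\beta=(k!\,\#V)^{1/k}/m$. Lemma \ref{elem}$(c)$, with $d=\lceil(q\theta(1+1/k)\nu_w)^k\rceil$, gives
\begin{equation}\label{beta}
k\beta\ge(k+1)\theta t\nu_w-o(1),
\end{equation}
uniformly in $Z$.

Cut $\Lambda(G)$ and $\Lambda(mL)$ into slices by fixing the exponent $\gamma$ of the variables $(u,u')$. Let $a_\gamma$ and $b_\gamma$ be the respective cardinalities. The $v$-weight is a constant $v_\gamma$ on each slice.

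Put $f_\gamma=(k!\,b_\gamma)^{1/k}/m$. When $b_\gamma>0$, formula \eqref{sum} and Lemma \ref{elem}$(a)$ give
\[
a_\gamma\le b_\gamma\max\Big(0,1-\frac\beta{f_\gamma}\Big)^k\le b_\gamma\,\frac{f_\gamma}{f_\gamma+k\beta}.
\]
When $b_\gamma=0$ we have $a_\gamma=0$ too.

Give the slice $\gamma$ the probability $b_\gamma e^{-v_\gamma/m}/\Phi(mL)$, and let $\bar f$ be the mean of $f_\gamma$. The function $f\mapsto f/(f+k\beta)$ is concave, so
\begin{equation}\label{upper}
\frac{\Phi(G)}{\Phi(mL)}\le\frac{\bar f}{\bar f+k\beta}.
\end{equation}

If \eqref{mean} fails, then Lemma \ref{elem}$(b)$, applied to each slice, gives $\bar f\le k+1+o(1)$. By \eqref{beta}, the right hand side of \eqref{upper} is then at most $(1+\theta t\nu_w)^{-1}+o(1)$. For large $m$ this contradicts \eqref{lower} and the choice of $\delta$. This proves \eqref{mean}.

\emph{Step 5: conclusion.} Let $v_\epsilon$ be the monomial valuation at $\eta$ which has the weights of $v$ on the $u_j$, weight $\epsilon>0$ on each $z_j$, and weight $0$ on $u'$. Its centre on $X$ is $y$, and $a(v_\epsilon)=a(v)+k\epsilon$. The set of $v$-weights of monomials is discrete, so for small $\epsilon$
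\[
v_\epsilon(s_i)=v(s_i)+\epsilon|\zeta_i|\qquad(i=1,\dots,N).
\]
By \eqref{mean}, the derivative of $F(v_\epsilon,s)$ at $\epsilon=0$ is negative. Hence $\Psi(y)<\Psi(x)$ for all $y$ in a dense open subset of $Z$.

By Proposition \ref{semi}$(a)$, this open subset is covered by countably many closed sets on which $\Psi<\Psi(x)$. Since $\C$ is uncountable, one of them contains $Z$. It therefore contains $x$, which is absurd.
\end{proof}

\begin{corollary}\label{iso1}
Let $P_1,\dots,P_r$ be nef line bundles with $\sum P_i$ ample at $x$. Let $\nu_i$ be positive integers with $\nu(P_i)\le\nu_i\le n$, and let $a_i>e\nu_i$ be rational. Then $\sum a_iP_i$ isolates $x$.
\end{corollary}

\begin{proof}
Choose a rational $c>e$ with $c\nu_i<a_i$ for all $i$, and put $M_i=c\nu_iP_i$. Let $Z\ni x$ have dimension $k>0$. Since $(\sum P_i)^k\cdot Z>0$, there are integers $k_i\ge0$ with sum $k$ such that $P_1^{k_1}\cdots P_r^{k_r}\cdot Z\ge1$.

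Take $w_i=k_i/\nu_i$; only finitely many such vectors occur. Then $\nu_w=k$, and
\[
M_w^k\cdot Z\ge c^k\,k!\prod_i\frac{k_i^{k_i}}{k_i!}>e^kk!\ge k!\prod_{j=1}^k\Big(1+\frac1j\Big)^j=(k+1)^k .
\]
So Theorem \ref{crit} applies with $k_0=0$ and any ample $A$. By Lemma \ref{tie}, $\sum M_i+\eta\sum P_i$ isolates $x$ for every rational $\eta>0$. For small $\eta$, this divisor differs from $\sum a_iP_i$ by a non-negative combination of the $P_i$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mixed}]
The $P_i$ with $\nu(P_i)=0$ are numerically trivial. For the others $m_i>e\,\nu(P_i)$, because $e$ is irrational. So $\sum m_iP_i$ isolates every point of $X$, by Corollary \ref{iso1}.
\end{proof}

\section{Locally symmetric varieties}

We return to the notation of Theorem \ref{main} and \S\ref{lsv}, with $n=\dim\Omega$. The results above are applied on $\bar X$.

For a ball quotient the class $L$ need not be divisible by $n+1$. The next lemma recovers all but one of the factors $n+1$ that divisibility would give.

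\begin{lemma}\label{degree}
Let $\Omega$ be a ball, and let $Z\subset\bar X$ be a subvariety of dimension $k>0$ which meets $X$. Then $L^k\cdot Z$ is a positive multiple of $(n+1)^{k-1}$.
\end{lemma}

\begin{proof}
Put $h=c_1(L)/(n+1)$. By Hirzebruch proportionality for Chern forms, together with (M1) and (M2), the total Chern class of $\Omega^1_{\bar X}(\log B)$ in real cohomology is $(1+h)^{n+1}$. Its $k$-th Newton power sum is therefore $(n+1)h^k$. This power sum is a polynomial with integer coefficients in the Chern classes. Hence $(n+1)h^k\cdot Z$ is an integer. It is positive because $L$ is nef, and ample at the points of $X$.
\end{proof}

\begin{proposition}\label{iso2}
For every $x\in X$ and every $m\ge m_0$, the divisor $(m-1)L$ isolates $x$.
\end{proposition}

\begin{proof}
\emph{Cases $(ii)$, $(iii)$, $(iv)$.} Let $n_i=\dim\Omega_i$, and let $L_i$ be the extension to $\bar X$ of the canonical bundle of $\Omega_i$. By \S\ref{lsv} each $L_i$ is nef and $L\equiv\sum L_i$. The $(n_i+1)$-st power of the Chern form of $L_i$ vanishes, so $\nu(L_i)\le n_i$. Corollary \ref{iso1} with $P_i=L_i$ settles $(iv)$, and $(iii)$ is a special case.

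A Lie ball $\Omega_i$ is an open subset of a quadric of dimension $n_i$, and its canonical bundle is $\calO(-n_i)$. The bundle $\calO(-2)$ is homogeneous under $\Aut(\Omega_i)^0$, since $-1$ acts trivially on it. So it extends to a nef line bundle $P_i$ on $\bar X$ with $L_i\equiv\frac{n_i}2P_i$. For a disc we take $P_i=L_i$. In both cases the coefficient of $P_i$ in $6L$ is at least $3n_i>en_i$. This settles $(ii)$.

\emph{Case $(i)$.} By $(iii)$ we may assume $n\ge2$. Let $k_0$ be the largest integer with $3^{k_0-1}<n+1$; then $1\le k_0<n$. If $Z\ni x$ has dimension $k>k_0$, then $n+1\le 3^{k-1}$, and Lemma \ref{degree} gives
\[
\big((3L)^k\cdot Z\big)^{1/k}\ge3(n+1)^{1-1/k}\ge3^{1/k}(n+1)>\Big(1+\frac1k\Big)n .
\]

Let $A$ be any ample $\Q$-divisor and put $L_A=L+A/6$. Apply Theorem \ref{crit} with $r=1$, $M_1=3L$, $\nu_1=n$ and ample part $A/2$. We get $D\sim_\Q3L_A$, lc at $x$, with an lc centre through $x$ of dimension at most $k_0$.

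Now apply (V5) repeatedly, using $L_A^k\cdot Z>(n+1)^{k-1}$. We reach a divisor $D'\equiv\lambda L_A$, lc at $x$ and with $\{x\}$ as an lc centre, where
\[
\lambda\le3+\sigma,\qquad \sigma=\sum_{k=1}^{k_0}k\,(n+1)^{1/k-1}.
\]
We have $\sigma<5/2$ in every case:
\begin{itemize}
\item[-] if $k_0=1$, then $\sigma=1$;
\item[-] if $k_0=2$, then $n+1\ge4$ and $\sigma\le2$;
\item[-] if $k_0=3$, then $n+1\ge10$ and $\sigma<2.3$;
\item[-] if $k_0\ge4$, then
\[
\sigma\le1+2\cdot3^{-3/2}+\binom{k_0+1}2\,3^{-2(k_0-1)/3}\le1+2\cdot3^{-3/2}+\frac{10}9<\frac52 .
\]
\end{itemize}
Thus $\frac{11}2L+A-D'$ is nef. By Lemma \ref{tie}, $6L$ isolates $x$.
\end{proof}

Since $S_m(X)=H^0(\bar X,K_{\bar X}+(m-1)L)$, this proves Theorem \ref{main}$(a)$.

For $(b)$ we pass to covers. Let $\Gamma'\subset\Gamma$ be a normal subgroup of finite index $d$, and let $X'=\Gamma'\backslash\Omega$. Choose a smooth projective toroidal compactification $\bar X'$, with boundary $B'$, so that the covering extends to a morphism $\pi:\bar X'\to\bar X$. Then $L'=K_{\bar X'}+B'=\pi^*L$.

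Multiplication sends $S_a(X')\otimes S_b(X')$ to $S_{a+b}(X')$. The trace of top forms gives a map $\Tr:S_m(X')\to S_m(X)$, which over $X$ is the sum along the fibres.

\begin{lemma}\label{cover}
$a)$ For $a\ge m_0$ and $x\in X$, the forms in $S_a(X')$ take arbitrary values on the $d$ points of $\pi^{-1}(x)$.

$b)$ Given a finite set $\Sigma\subset X$, one can choose $\Gamma'$ so that $S_2(X')$ separates any two points of $\pi^{-1}(\Sigma)$ and generates $1$-jets at each of them.
\end{lemma}

\begin{proof}
$a)$ Let $D$ be a divisor as in the definition of ``$(a-1)L$ isolates $x$''. As $\pi$ is \'etale over $X$, all points of $\pi^{-1}(x)$ are isolated in the non-klt locus of $\pi^*D$. The divisor $(a-1)L'-\pi^*D$ is nef and big, so Nadel vanishing gives the claim.

$b)$ Give $\Omega$ the invariant K\"ahler metric whose form $\omega$ represents $c_1(L)$. Only finitely many elements of $\Gamma$ move a given point of $\Omega$ by at most $2R$, and $\Gamma$ is residually finite. So we can choose the normal subgroup $\Gamma'$ such that $X'$ has injectivity radius at least $R$ at every $x'\in\pi^{-1}(\Sigma)$.

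The metric has non-positive curvature. By Lelong's monotonicity inequality, every curve $C\ni x'$ therefore satisfies
\[
L'\cdot C\ge\int_{C\cap X'}\omega\ge R^2\mult_{x'}C
\]
(cfr. \cite{HT}). Take $R^2>2n$, so that the Seshadri constant of $L'$ exceeds $2n$ at each of these points.

On the blow-up of two of the points, the pull-back of $L'$ minus $n(E_1+E_2)$ is then nef and big. On the blow-up of one of them, the pull-back of $L'$ minus $(n+1)E$ is nef and big. Kawamata--Viehweg vanishing gives the claim for $K_{\bar X'}+L'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}$(b)$]
Let $m\ge2m_0+2$, and let $\xi\subset X$ be a subscheme of length $2$. Trivialize $K_X$ on $\xi$, and suppose that $S_m(X)\to\calO_\xi$ is not onto. Let $\lambda\ne0$ be a linear form on $\calO_\xi$ which kills the image.

By part $(a)$, $\lambda$ is not a multiple of the evaluation at a point. Hence it kills no nonzero ideal, and the bilinear form $\lambda(fg)$ on $\calO_\xi$ is non-degenerate.

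Choose $\Gamma'$ as in Lemma \ref{cover}$(b)$ for the support of $\xi$. Put $\mathcal A=\calO_{\pi^{-1}(\xi)}\cong\calO_\xi^{\,d}$. This algebra has dimension $2d$, and the form $\lambda(\Tr(fg))$ is non-degenerate on it.

Let $E_a\subset\mathcal A$ be the image of $S_a(X')$. Then $E_aE_b\subset E_{a+b}$, and Lemma \ref{cover} gives:
\begin{itemize}
\item[-] for $a\ge m_0$, the space $E_a$ has dimension at least $d$ and contains a unit of $\mathcal A$;
\item[-] $E_2$ contains a unit $g$, and $g^{-1}E_2$ generates $\mathcal A$ as an algebra.
\end{itemize}

The trace of a form in $S_m(X')$ lies in $S_m(X)$. Hence $E_{m_0}$ and $E_{m-m_0}$ are orthogonal, and so $\dim E_{m-m_0}\le d$.

Put $E=E_{m-m_0-2}$. Since $m-m_0-2\ge m_0$, we have $\dim E\ge d$. The inclusions
\[
gE\subset E_2E\subset E_{m-m_0}
\]
are therefore equalities, and $\dim E=d$. Thus $E$ is stable under $g^{-1}E_2$, so it is an ideal of $\mathcal A$. But $E$ contains a unit, so $E=\mathcal A$ has dimension $2d$. This is a contradiction.
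\end{proof}

\section{Conclusion and Remarks}

The first consequence is a lower bound for Seshadri constants which involves neither the dimension nor the injectivity radius.

\begin{corollary}
Let $X$ be a compact ball quotient. Every subvariety $Z$ of dimension $k$ satisfies
\[
K_X^k\cdot Z\ge16^{-k}\mult_xZ
\]
at each of its points $x$. In particular, the Seshadri constant of $K_X$ is at least $1/16$ everywhere.
\end{corollary}

\begin{proof}
In the embedding by $|16K_X|$, the multiplicity of $Z$ at a point is at most its degree.
\end{proof}

On a product of upper half planes, a section of $mK$ is a form of classical parallel weight $2m$. So case $(iii)$ of Theorem \ref{main} gives the following.

\begin{corollary}
Let $F$ be any totally real field and $\Gamma\subset SL_2(F)$ a neat arithmetic group. The Hilbert cusp forms for $\Gamma$ of parallel weight $8$ have no common zero. Those of parallel weight $20$ separate points and tangent vectors of the Hilbert modular variety.
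\end{corollary}

\begin{corollary}
Let $X$ be a compact quotient of a product of balls by a torsion free lattice in $\prod SU(n_i,1)$. Then $|mK_X|$ is free for $m\ge4$ and very ample for $m\ge10$.
\end{corollary}

\begin{proof}
Here $L_i=(n_i+1)P_i$ for nef line bundles $P_i$ with $\nu(P_i)\le n_i$. So $3K_X$ isolates every point, by Corollary \ref{iso1}, and the proof of Theorem \ref{main} applies with $m_0=4$.
\end{proof}

\begin{remark}
We do not expect the constants to be optimal. Curves of genus $2$, and the Du Val double planes of \cite{Par} and \cite{Pol}, show that $m\ge3$ is needed for very ampleness.
\end{remark}

\begin{remark}
For general $\Omega$, the bound in Theorem \ref{main} is independent of the lattice and of the number of factors, but it grows with the dimension of the largest factor. We have not obtained an absolute bound for very ampleness when the factors have unbounded rank, for instance for Siegel spaces.
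\end{remark}

\begin{thebibliography}{OAI}
\small
\bibitem[AS]{AS} U.~Angehrn, Y.-T.~Siu, {\em Effective freeness and point separation for adjoint bundles.} Invent. Math. {\bf 122} (1995), 291--308.
\bibitem[Bom]{Bom} E.~Bombieri, {\em Canonical models of surfaces of general type.} Publ. Math. IH\'ES {\bf 42} (1973), 171--219.
\bibitem[Bor]{Bor} G.~Borrelli, {\em On the classification of surfaces of general type with non-birational bicanonical map and Du Val double planes.} arXiv preprint (2003).
\bibitem[Cat]{Cat} F.~Catanese, {\em Pluricanonical maps and the Fujita conjecture.} arXiv:2206.05142.
\bibitem[De]{De} J.-P.~Demailly, {\em Regularization of closed positive currents and intersection theory.} J. Algebraic Geom. {\bf 1} (1992), 361--409.
\bibitem[DD]{DD} G.~Di Cerbo, L.~F.~Di Cerbo, {\em Effective results for complex hyperbolic manifolds.} arXiv:1212.0501.
\bibitem[GL]{GL} L.~Ghidelli, J.~Lacini, {\em Logarithmic bounds on Fujita's conjecture.} arXiv:2107.11705.
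\bibitem[Han]{Han} Jingjun Han, {\em A linear bound for Fujita's freeness conjecture.} arXiv:2609.01574.
\bibitem[HL]{HL} Jiyuan Han, C.~Li, {\em Algebraic uniqueness of K\"ahler--Ricci flow limits and optimal degenerations of Fano varieties.} Geom. Topol. {\bf 28} (2024), 539--592.
\bibitem[HT]{HT} J.-M.~Hwang, W.-K.~To, {\em On Seshadri constants of canonical bundles of compact complex hyperbolic spaces.} Compositio Math. {\bf 118} (1999), 203--215.
\bibitem[JM]{JM} M.~Jonsson, M.~Musta\c t\u a, {\em Valuations and asymptotic invariants for sequences of ideals.} Ann. Inst. Fourier {\bf 62} (2012), 2145--2209.
\bibitem[JoM]{JoM} S.-Y.~Jow, E.~Miller, {\em Multiplier ideals of sums via cellular resolutions.} Math. Res. Lett. {\bf 15} (2008), 359--373.
\bibitem[Ko]{Ko} J.~Koll\'ar, {\em Shafarevich maps and automorphic forms.} Princeton University Press (1995).
\bibitem[La]{La} R.~Lazarsfeld, {\em Positivity in algebraic geometry II.} Springer (2004).
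\bibitem[Mu]{Mu} D.~Mumford, {\em Hirzebruch's proportionality theorem in the non-compact case.} Invent. Math. {\bf 42} (1977), 239--272.
\bibitem[OAI]{OAI} OpenAI, {\em Fujita's freeness conjecture.} Preprint (2026), github.com/openai/math.
\bibitem[Par]{Par} R.~Pardini, {\em The classification of double planes of general type with $K^2=8$ and $p_g=0$.} J. Algebra {\bf 259} (2003), 95--118.
\bibitem[Pol]{Pol} F.~Polizzi, {\em Surfaces of general type with $p_g=q=1$, $K^2=8$ and bicanonical map of degree 2.} arXiv:math/0311508.
\bibitem[Ta]{Ta} S.~Takagi, {\em Formulas for multiplier ideals on singular varieties.} Amer. J. Math. {\bf 128} (2006), 1345--1362.
\bibitem[Wu]{Wu} J.~Wu, {\em Poincar\'e series and very ampleness criterion for pluri-canonical bundles.} arXiv:1504.00081.
\bibitem[Ye]{Ye} S.-K.~Yeung, {\em Very ampleness of line bundles and canonical embedding of coverings of manifolds.} Compositio Math. {\bf 123} (2000), 209--223.
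\end{thebibliography}
\end{document}
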